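\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\mathsf b}
\newcommand{\ii}{\mathsf i}
\newcommand{\ee}{\mathbf e}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\Li}{Li_2}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[A Jones function for every hyperbolic knot]{A Jones function for every hyperbolic knot\\ from the Teichm\"uller TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate a canonical function to every hyperbolic knot in a rational homology sphere. With respect to triangulations built from the Epstein--Penner decomposition, it has the three properties conjectured by Andersen and Kashaev. In particular, it decays at the rate given by the hyperbolic volume.
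\end{abstract}

\maketitle

\section{Introduction}

Quantum Teichm\"uller theory \cite{K,CF} was extended to a TQFT by Andersen and Kashaev \cite{AK}. For a hyperbolic knot $K$ in a closed 3-manifold $M$, they conjectured that this TQFT is governed by one function $J_{M,K}(\hbar,x)$, now called the Jones function. Its Laplace transform should be the partition function of an ideal triangulation of $M\setminus K$. Its value at $x=0$ should be a residue of the partition function of an H-triangulation, that is, of a one-vertex triangulation of $M$ having $K$ as an edge. Finally, this value should decay as $\exp(-\Vol(M\setminus K)/2\pi\hbar)$. They checked this for the knots $4_1$ and $5_2$.

Later work has addressed the form of the conjecture which asks for suitable triangulations to exist. Ben Aribi, Gu\'eritaud and Piguet-Nakazawa \cite{BGP} treated the hyperbolic twist knots, and Uemura \cite{U} the knot $7_3$. Ben Aribi and Wong \cite{BW} obtained the Jones function and its decay from a geometric triangulation satisfying matrix conditions called FAMED, and Wong \cite{W1} allowed flat tetrahedra and weaker conditions. This approach has been carried out by computer for about $42{,}000$ knots \cite{BGW}. Kambampati \cite{Kam} showed that Wong's condition on the longitude holds for all ordered triangulations of hyperbolic knot complements in $S^3$ with an angle structure. He left open the further conditions needed for the Jones function, as well as the existence of suitable triangulations.

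In this paper, we construct the Jones function, the ideal triangulations and the H-triangulations for all hyperbolic knots, with no combinatorial hypothesis. We also show that the function obtained is an invariant of the knot. The rest of this introduction contains the definitions, the precise statements, and a description of what remains open.

\subsection{Partition functions}
Let $X$ be a connected closed oriented triangulated pseudo 3-manifold, and $\Delta_i(X)$ its set of $i$-cells. Its dual spine $P=P(X)$ is a deformation retract of $X\setminus\Delta_0(X)$. One calls $X$ \emph{admissible} if $H_2(P,\Z)=0$.

We order the vertices of each tetrahedron $T$, and denote by $\varepsilon_T=\pm1$ the sign of this order. The face $\partial_iT$ opposite to the vertex $i$ has the sign $(-1)^i\varepsilon_T$. A \emph{shape} $\alpha$ gives the pairs of opposite edges $01|23$, $02|13$, $03|12$ of each tetrahedron positive angles $\alpha_1,\alpha_2,\alpha_3$ with sum $\pi$. The \emph{weight} $\omega_X(e)$ is the total angle around the edge $e$, and $e$ is \emph{balanced} if $\omega_X(e)=2\pi$. An \emph{angle structure} is a shape for which all edges are balanced.

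Let $Q=\hbar^{-1/2}=\la+\la^{-1}$, and let $\Phi=\Phi_\la$ be Faddeev's quantum dilogarithm (Appendix~A). We set
\begin{equation}\label{eq:F}
F_{\alpha_1\alpha_2\alpha_3}(t)=\frac{e^{Q\alpha_3t}}{\Phi\left(t-\ii Q(\pi-\alpha_1)/2\pi\right)},
\end{equation}
and we let $f_T$ be this function if $\varepsilon_T=1$, and its complex conjugate if $\varepsilon_T=-1$. We write $A\doteq B$ when $A$ and $B$ differ by a factor of modulus one which depends only on $\hbar$ and the angles. The partition function of \cite[Theorem~4]{AK} is
\begin{equation}\label{eq:Z}
Z_\hbar(X,\alpha)\doteq\int_{\R^{\Delta_2(X)}}\prod_T\delta(x_0+x_2-x_1)\,e^{2\pi\ii\varepsilon_Tx_0(x_3-x_2)}f_T(x_3-x_2)\,dx,
\end{equation}
where $x_i=x(\partial_iT)$.

Formula \eqref{eq:Z} assumes that the gluings preserve the vertex orders. We do not require this, and use the cones over bigons of \cite[Section~7]{AK} for the other gluings. Thus we write the permutation of the three vertices as a word in $(01)$ and $(12)$, and insert for each letter the kernel
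\begin{equation}\label{eq:cones}
\delta(x+x')e^{\mp\ii\pi x^2}\qquad\text{or}\qquad e^{\mp\ii\pi(x-x')^2},
\end{equation}
respectively. Such a cone joins two faces of the same sign $\pm$, and its own faces have the sign $\mp$.

\subsection{Length systems}
A \emph{length system} on $X$ assigns to each tetrahedron a function $l$ on its six edges, taken modulo constants, so that the two functions induced on any face differ by a constant. Let $\ZZ$ be the lattice of integral length systems. On each tetrahedron we put
\begin{equation}\label{eq:y}
\begin{gathered}
y_1=l_{01}+l_{23},\quad y_2=l_{02}+l_{13},\quad y_3=l_{03}+l_{12},\\
t=y_2-y_3,\quad \tau=\varepsilon_T(y_1-y_2),
\end{gathered}
\end{equation}
and we denote by $W_T(l)$ the Wigner function of $f_T$ at $(t,\tau)$ (Appendix~B).

\begin{theorem}\label{th:wigner}
For any admissible $X$ and any shape $\alpha$,
\[
|Z_\hbar(X,\alpha)|^2=\frac1{|H^2(P,\Z)|}\int_{\ZZ\otimes\R}\prod_TW_T(l)\,dl,
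\]
where $dl$ gives $\ZZ$ covolume one. The right hand side does not depend on the vertex orders.
\end{theorem}

This is proved in Section~\ref{sec:lagr}. The proof identifies the Lagrangian subspace selected by the face integrals, in agreement with the picture of Dimofte \cite{D}. For ordered triangulations of knot complements in $S^3$, this identification is the face--edge duality of \cite{Kam}. We need it for all $X$, together with the exact measure. Circle valued length systems appear in \cite{AK2}. The integral above is of the type introduced in \cite{KLV}, for which Wong \cite{W2} has obtained related norm formulae.

\subsection{Layered shapes}
A tetrahedron is \emph{thick} if its angles are positive, and \emph{flat} if they are $\pi,0,0$.

\begin{definition}
A \emph{layered shape} is an assignment of angles for which every tetrahedron is thick or flat, and the flat ones can be listed as $T_1,\dots,T_n$ with the following property. Each $T_j$ has an edge of angle $\pi$ whose image $e_j\in\Delta_1(X)$ is the image of no other edge of $T_j,\dots,T_n$.
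\end{definition}

Every shape is a layered shape with $n=0$. For a layered shape $\alpha_0$ we define $Z_\hbar(X,\alpha_0)$ as the limit over shapes $\alpha\to\alpha_0$, as suggested in \cite{AK}. We shall see that this limit exists.

From now on, $K$ is an oriented hyperbolic knot with meridian $\mu$ in an oriented rational homology sphere $M$. This loses no generality. Indeed, H-triangulations of other manifolds are not admissible, and any admissible knot complement is the complement of a knot in a rational homology sphere.

\begin{theorem}\label{th:jones}
Let $X$ be any ideal triangulation of $M\setminus K$, and $\alpha_0$ a layered shape with all edges balanced. There is a smooth function $J=J_{X,\alpha_0}$ on $\R_{>0}\times\R$, of Schwartz class in $x$, such that for $\alpha=\alpha_0$ and for every angle structure $\alpha$,
\begin{equation}\label{eq:laplace}
Z_\hbar(X,\alpha)\doteq\int_{\R+\ii m(\alpha)/(2\pi\sqrt\hbar)}J(\hbar,x)\,e^{-x\lambda(\alpha)/\sqrt\hbar}\,dx .
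\end{equation}
Here $m$ and $\lambda$ are fixed multiples of the changes, from $\alpha_0$ to $\alpha$, in the angular holonomies of the meridian and the rational longitude. The function $J$ extends holomorphically to the strip swept out by the contours.
\end{theorem}

A layered shape with all edges balanced is \emph{complete} if it is obtained by straightening $X$ in the complete hyperbolic metric. That is, each tetrahedron becomes a positively oriented or flat ideal tetrahedron, with distinct vertices and with the given angles. For example, every geometric triangulation carries a complete shape.

\begin{theorem}\label{th:volume}
If $\alpha_0$ is complete, then there is a constant $C>0$ such that
\[
|J_{X,\alpha_0}(\hbar,0)|=(C+o(1))\,e^{-\Vol(M\setminus K)/2\pi\hbar}\qquad(\hbar\to0).
\]
The same holds for $|Z_\hbar(X,\alpha_0)|$, with another constant.
\end{theorem}

These two theorems are proved in Sections~\ref{sec:jones} and~\ref{sec:limit}.

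\subsection{Invariants of knots}
Consider the canonical decomposition of $M\setminus K$ into convex ideal polyhedra \cite{EP}. Triangulate each cell as a cone from one of its vertices. Every polygonal face then receives two triangulations, which we call bottom and top. Join them by any sequence of flips, and insert a \emph{stack} of flat tetrahedra, one for each flip \cite{PP,HRS}. We call the result an \emph{Epstein--Penner triangulation}.

Its hyperbolic angles form a complete layered shape $\alpha_0$. To see that it is layered, list each stack from the bottom, and let $e_j$ be the diagonal removed by the $j$-th flip. Our main result is the following.

\begin{theorem}\label{th:main}
For every hyperbolic knot $K$ in a rational homology sphere $M$, there is a smooth function $J_{M,K}$ on $\R_{>0}\times\R$, determined by $(M,K)$ up to a phase depending only on $\hbar$, with the following properties.
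\begin{enumerate}
\item For every Epstein--Penner triangulation $X$ of $M\setminus K$, formula \eqref{eq:laplace} holds with $J=J_{M,K}$, for the complete shape and for all angle structures.
\item Each such $X$ gives rise to an H-triangulation $Y$ of $(M,K)$ for which
\[
\lim_{\omega_Y\to\omega_0}\left|\Phi\left(\frac{\pi-\omega_Y(K)}{2\pi\ii\sqrt\hbar}\right)Z_\hbar(Y)\right|=|J_{M,K}(\hbar,0)|.
\]
Here $\omega_0$ equals $0$ on $K$ and $2\pi$ on the other edges. It is a limit of weights of shapes on $Y$, and the limit above is taken over all shapes.
\item There is a constant $C>0$ with $|J_{M,K}(\hbar,0)|\sim Ce^{-\Vol(M\setminus K)/2\pi\hbar}$. Hence
\[
\lim_{\hbar\to0}2\pi\hbar\log|J_{M,K}(\hbar,0)|=-\Vol(M\setminus K).
\]
\end{enumerate}
\end{theorem}

The residue in (2) is computed in Section~\ref{sec:H}, and the invariance rests on Section~\ref{sec:pachner}. Section~\ref{sec:EP} supplies the geometric input and concludes the proof.

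\begin{remark}
If $M$ is a $\Z/2\Z$-homology sphere, for example $S^3$, then some Epstein--Penner triangulation has an angle structure \cite{HRS}. In that case (1) holds on an open set of values of $\lambda$. The shift of the contour in \eqref{eq:laplace} is as in \cite{BGP,BW}. Ge \cite{Ge} has announced that geometric triangulations always exist. Theorems~\ref{th:jones} and~\ref{th:volume} apply to those, but we do not use his result.
\end{remark}

\subsection{Future perspectives}
As worded in \cite{AK}, the conjecture asks for the same function to serve for \emph{all} triangulations with the required shapes. We do not prove this. We obtain one function for all Epstein--Penner triangulations, and for all triangulations related to them by Pachner moves through layered shapes. For any other triangulation, Theorem~\ref{th:jones} gives a function which we are unable to compare with $J_{M,K}$. Likewise, (2) is proved only for the H-triangulations described in Section~\ref{sec:H}.

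The missing comparison would have a classical consequence. Combined with part (3), it would bound by $\Vol(M\setminus K)$ the volume of every angle structure with vanishing peripheral holonomy. This is a case of a conjecture of Casson, whose relation to the TQFT was pointed out in \cite{BW}.

\section{The symplectic space of edge lengths}\label{sec:sympl}

For a tetrahedron $T$, let $V_T=\R^3/\R(1,1,1)$ be the space of the triples $y$ in \eqref{eq:y}, and let $\ee_1,\ee_2,\ee_3$ be the images of the unit vectors. We use the coordinates $(t,\tau)$ and the form $\Omega=\tau t'-t\tau'$. Then
\[
\Omega(\ee_1,\ee_2)=\Omega(\ee_2,\ee_3)=\Omega(\ee_3,\ee_1)=\varepsilon_T,\qquad
\Omega(\ee_1,\cdot)=\varepsilon_Tt,\qquad\Omega(\ee_3,\cdot)=\tau .
\]
In particular $\Omega$ depends only on the orientation. We put $V=V(X)=\bigoplus_TV_T$.

Any family $l$ of functions on the edges of the tetrahedra has an image $y(l)\in V$. Let $v_e$ be the image of the indicator function of $e\in\Delta_1(X)$. Let $E$ be the real span of the $v_e$, and $\Lambda$ their integral span. A variation of angles $\delta$ defines a vector $\delta^\sharp\in V$ by
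\[
\Omega(\delta^\sharp,y)=\delta\cdot y:=\sum_T\sum_j\delta_jy_j .
\]
Since $\delta\cdot v_e$ is the variation of $\omega_X(e)$, the weights are preserved exactly when $\delta^\sharp\in E^\perp$.

Let $(i,j,k,n)$ be a positively oriented ordering of the vertices of $T$, and let $\ee_{ij}$ be the vector of the pair containing the edge $ij$. Set $\eta(i;jk)=l_{jk}-l_{ij}-l_{ik}$. Then
\begin{equation}\label{eq:corner}
\Omega(\ee_{ij},y(l))=(l_{ik}+l_{jn})-(l_{in}+l_{jk})=\eta(i;jn)-\eta(i;jk).
\end{equation}
For a closed normal curve $\gamma$ in a vertex link, let $v_\gamma$ be the sum of the vectors $\pm\ee_{ij}$ over the corners cut off by $\gamma$. The sign is $+$ when $\gamma$ runs from the face $ijk$ to the face $ijn$. Thus $\delta\cdot v_\gamma$ is the variation of the angular holonomy of $\gamma$. Summing \eqref{eq:corner} along $\gamma$, we get
\begin{equation}\label{eq:hol}
\Omega(v_\gamma,y(l))=\sum_{\text{faces crossed by }\gamma}(\eta_{\rm before}-\eta_{\rm after}).
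\end{equation}

We use the theorem of Neumann and Zagier \cite{NZ,N} in the following form. Suppose that $X$ is an ideal triangulation of $M\setminus K$, with cusp torus $\mathbb T$. Then $E$ is isotropic of dimension $|\Delta_3(X)|-1$, and $\gamma\mapsto v_\gamma$ induces an isomorphism $H_1(\mathbb T,\R)\to E^\perp/E$. Moreover, $\Omega(v_\gamma,v_{\gamma'})=\pm2\,\gamma\cdot\gamma'$ with a universal sign.

\section{Tetrahedral functions and their symmetries}\label{sec:tet}

Put $f_\alpha=\bigotimes_Tf_T$, and let $\rho$ denote the Weyl operators of Appendix~B. On $V_T$ we have $\delta^\sharp=(-\varepsilon_T\delta_1,-\delta_3)$, so substitution in \eqref{eq:F} gives
\begin{equation}\label{eq:shift}
f_{\alpha+\delta}\doteq\rho\left(\ii Q\delta^\sharp/2\pi\right)f_\alpha .
\end{equation}

\begin{lemma}\label{lem:sym}
As a function on $V_T$, the Wigner function $W_T$ does not depend on the order of the vertices.
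\end{lemma}

\begin{proof}
Complex conjugation changes the sign of $\tau$ in a Wigner function. So, as a function of $y$, $W_T$ does not depend on $\varepsilon_T$, and we may take $\varepsilon_T=1$. In our notation, the identities of \cite[Section~4]{AK} read
\[
F_{\alpha_1\alpha_2\alpha_3}(t)\doteq e^{-\ii\pi t^2}\int_\R F_{\alpha_2\alpha_3\alpha_1}(s)e^{-2\pi\ii st}ds,\qquad
\overline{F_{\alpha_1\alpha_2\alpha_3}(t)}\doteq e^{\ii\pi t^2}F_{\alpha_1\alpha_3\alpha_2}(-t).
\]
For the corresponding Wigner functions they give
\[
W_{\alpha_1\alpha_2\alpha_3}(t,\tau)=W_{\alpha_2\alpha_3\alpha_1}(-t-\tau,t)=W_{\alpha_1\alpha_3\alpha_2}(-t,t+\tau).
\]
These two substitutions permute $y_1,y_2,y_3$ in the same way as the angles.
\end{proof}

A change of orders is a symplectic change of coordinates on $V$. By the lemma, the corresponding metaplectic operator carries the old $f_\alpha$ to the new one, up to a phase. We may therefore choose the orders freely. For a layered shape, we always choose them so that $\alpha_1=\pi$ on the flat tetrahedra. Formula \eqref{eq:F} then still makes sense.

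\begin{lemma}\label{lem:cone}
Let $\alpha_0$ be a layered shape. Put $\Gamma=\prod_T\Gamma_T$, where $\Gamma_T=\{0\}$ if $T$ is thick and $\Gamma_T=\R_{\ge0}\ee_2\cup\R_{\ge0}\ee_3$ if $T$ is flat.
\begin{enumerate}
\item The functions $f_\alpha$, for non-negative angles $\alpha$ near $\alpha_0$, are bounded along $\Gamma$ in the sense of Appendix~B. So are their derivatives in $\hbar$ of any fixed order, and so are the functions $e^{-\epsilon|t|^2}f_\alpha$ with $0<\epsilon<1$.
\item $\Gamma\cap E^\perp=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:inversion} and \eqref{eq:tail}, we can write
\begin{equation}\label{eq:split}
f_T(t)=a_-(t)+a_+(t)e^{-\ii\pi\varepsilon_Tt^2},
\end{equation}
with $a_-$ supported in $t\le1$ and $a_+$ supported in $t\ge-1$. All derivatives of $a_-$ are $O(e^{-Q\alpha_3|t|})$, and all derivatives of $a_+$ are $O(e^{-Q\alpha_2|t|})$, uniformly as long as $\alpha_1$ stays away from $0$. Derivatives in $\hbar$ cost only polynomial factors. As $\ee_3=(-1,0)$ and $\ee_2=(1,-\varepsilon_T)$, part (1) follows from Appendix~B.

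Let $v\in\Gamma\cap E^\perp$, and suppose that $v$ vanishes on $T_1,\dots,T_{j-1}$. Then $0=\Omega(v_{e_j},v)=\pm t_{T_j}(v)$. The only point of $\Gamma_{T_j}$ with $t=0$ is the origin, so $v$ vanishes on $T_j$. Part (2) follows by induction.
\end{proof}

\section{The Lagrangian of a triangulation}\label{sec:lagr}

By definition, $\ZZ$ is the kernel of the map
\[
d\colon\bigoplus_{\Delta_3(X)}\Z^6/\Z\to\bigoplus_{\Delta_2(X)}\Z^3/\Z
\]
which takes the difference of the two restrictions to each face.

\begin{lemma}\label{lem:exact}
We have $\coker d\cong H^2(P,\Z)$, and there is an exact sequence
\[
0\to\Z^{\Delta_1(X)}/\Z\to\ZZ\to H^1(P,\Z)\to0 .
\]
If $[l]\in H^1(P,\Z)$ is the class of $l\in\ZZ$, then $\Omega(v_\gamma,y(l))=\langle[l],\gamma\rangle$.
\end{lemma}

\begin{proof}
Before dividing by constants, $d$ is the direct sum of the coboundary maps of the links of the edges. These links are circles, so the kernel and the cokernel are both $\Z^{\Delta_1(X)}$. On the constants, $d$ is the coboundary map of the dual graph $G\subset P$. The snake lemma gives the exact sequence
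\[
0\to\Z\to\Z^{\Delta_1(X)}\to\ZZ\to H^1(G,\Z)\to\Z^{\Delta_1(X)}\to\coker d\to0,
\]
in which the map out of $H^1(G,\Z)$ is the coboundary of $P$. This proves the first two claims.

The class $[l]$ is represented by the constants $c$ by which $l$ increases across the faces. Adding $c$ to $l$ subtracts $c$ from $\eta$, so the last claim follows from \eqref{eq:hol}.
\end{proof}

\begin{proposition}\label{prop:kernel}
If $X$ is admissible, then $Z_\hbar(X,\alpha)\doteq\langle\kappa_X,f_\alpha\rangle$, where $\kappa_X$ is a Gaussian distribution independent of $\hbar$ and $\alpha$. The map $y$ is an isomorphism from $\ZZ\otimes\R$ onto the Lagrangian $L_X$ of $\kappa_X$, and the measure of $\kappa_X$ is $|H^2(P,\Z)|^{-1}dl$.
\end{proposition}

\begin{proof}
Write the integral \eqref{eq:Z} as $\int e^{2\pi\ii\Psi}f_\alpha(t)\,dx\,dr\,ds\,dt$, with
\[
\Psi=\sum_T\varepsilon_T\bigl(x_0t+r(x_0+x_2-x_1)+s(x_3-x_2-t)\bigr),
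\]
where $r,s,t$ are attached to $T$. The contribution of $T$ to $\partial\Psi/\partial x_i$ is $(-1)^i\varepsilon_Tp_i$, where
\[
(p_0,p_1,p_2,p_3)=(t+r,\ r,\ r-s,\ -s).
\]
The equations $\partial_r\Psi=\partial_s\Psi=0$ eliminate $x_1$ and $x_3$. The remaining five variables of $T$ are related to a function $l\in\R^6/\R$ by the unimodular substitution
\[
x_0=l_{13}-l_{23},\quad x_2=l_{03}-l_{13},\quad r=l_{03}-l_{02},\quad s=l_{01}-l_{02},\quad t=y_2-y_3 .
\]
One checks that on each of the four faces $ijk$, with $i<j<k$,
\[
x=l_{ik}-l_{jk},\qquad p=l_{ik}-l_{ij},
\]
and that $-\partial_t\Psi=\varepsilon_T(s-x_0)=\varepsilon_T(y_1-y_2)=\tau$.

Two glued faces have opposite signs and share the variable $x$. The equation $\partial_x\Psi=0$ says that they share $p$ as well, so $l$ agrees on them up to a constant.

If one of the cones \eqref{eq:cones} is inserted, its critical equations give $(x',p')=(-x,p-x)$ or $(x',p')=(x-p,-p)$. These are the unimodular changes of $(x,p)$ caused by exchanging the first two or the last two vertices of the face. So the conclusion is the same.

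Hence the critical equations are unimodularly equivalent to $d(l)=0$. By Lemma~\ref{lem:exact} and admissibility, $\coker d=H^2(P,\Z)$ is finite. The equations are therefore independent, and the product of their delta-functions is $|\coker d|^{-1}dl$. Lemma~\ref{lem:phase} now applies.
\end{proof}

Theorem~\ref{th:wigner} follows from this proposition and Lemma~\ref{lem:sym}. Since $E\subset L_X$, we have $L_X\subset E^\perp$. Lemmas~\ref{lem:cone} and~\ref{lem:pair} then show that $\langle\kappa_X,f_\alpha\rangle$ converges to $\langle\kappa_X,f_{\alpha_0}\rangle$ as $\alpha$ tends to a layered shape $\alpha_0$.

\section{The Jones function}\label{sec:jones}

Let $X$ be an ideal triangulation of $M\setminus K$. It is admissible, and $H^1(P,\Z)\cong\Z$. Choose $l_0\in\ZZ$ whose class generates $H^1(P,\Z)$ and satisfies $k=\langle[l_0],\mu\rangle>0$, and put $u=y(l_0)/k$. By Lemma~\ref{lem:exact},
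\[
L_X=E\oplus\R u,\qquad\Omega(v_\mu,u)=1,\qquad k\,|H^2(P,\Z)|=|H_1(M,\Z)|.
\]
The last equality holds because $H_1(M,\Z)=H_1(P,\Z)/\langle\mu\rangle$. Modulo $E$, the vector $u$ is a multiple of $v_\gamma$, where $\gamma$ is the rational longitude. The measure of $\kappa_X$ is $|H_1(M,\Z)|^{-1}$ times the one which gives $\Lambda\oplus\Z u$ covolume one.

\begin{definition}\label{def:kappa}
Let $\kappa_\mu$ be the Gaussian distribution with Lagrangian $L_\mu=E\oplus\R v_\mu$ whose measure is $|H_1(M,\Z)|^{-1}$ times the one giving $\Lambda\oplus\Z v_\mu$ covolume one. For any layered shape $\alpha$, we set
\[
J_{X,\alpha}(\hbar,x)=\langle\kappa_\mu,\rho(xu)f_\alpha\rangle,\qquad x\in\R .
\]
\end{definition}

By Lemmas~\ref{lem:cone} and~\ref{lem:pair}, this function is well defined, smooth in $(\hbar,x)$ and of Schwartz class in $x$. It is the limit of $J_{X,\alpha'}$ over shapes $\alpha'\to\alpha$. It does not change if a vector of $E$ is added to $u$.

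\begin{proof}[Proof of Theorem~\ref{th:jones}]
Choose symplectic coordinates in which $u$ and $v_\mu$ are the position and momentum directions of the last variable. There $\kappa_\mu=\kappa\otimes\delta$, where $\kappa$ has Lagrangian $E$. Comparing measures, we get $\kappa_X=\kappa\otimes1=\int\rho(-xu)\kappa_\mu\,dx$, for a suitable choice of the phase of $\kappa_\mu$. By Lemma~\ref{lem:pair},
\begin{equation}\label{eq:int}
Z_\hbar(X,\alpha)\doteq\int_\R J_{X,\alpha}(\hbar,x)\,dx .
\end{equation}
This is \eqref{eq:laplace} for $\alpha=\alpha_0$.

Put $c=\ii Q/2\pi$. By \eqref{eq:shift}, the function $I(v)=\langle\kappa_\mu,\rho(v)f_{\alpha_0}\rangle$ is holomorphic on the convex tube formed by the sets $V+c(\alpha-\alpha_0)^\sharp$, where $\alpha$ runs over all shapes. For $w\in L_\mu$ we have
\[
I(v+w)=e^{-\ii\pi\Omega(w,v)}I(v).
\]
By analytic continuation, this holds for complex $w$ whenever both points lie in the tube. Therefore
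\[
J(z):=e^{\ii\pi\Omega(w,zu)}I(zu+w)
\]
is independent of $w\in L_\mu\otimes\mathbb C$, and it is holomorphic wherever some such $w$ is available.

Let $\alpha$ be an angle structure, and put
\[
m=(\alpha_0-\alpha)\cdot v_\mu,\qquad\lambda=(\alpha_0-\alpha)\cdot u .
\]
Since $(\alpha-\alpha_0)^\sharp\in E^\perp$, we have $(\alpha-\alpha_0)^\sharp=mu+w$, with $w\in L_\mu$ and $\Omega(w,u)=-\lambda$. For real $x$ and $z=x+cm$, formula \eqref{eq:shift} gives
\[
J_{X,\alpha}(\hbar,x)\doteq e^{\ii\pi c\lambda x}I(zu+cw)=e^{\ii\pi c\lambda(x+z)}J(z)\doteq e^{-Q\lambda z}J(z).
\]
Letting $\alpha\to\alpha_0$, we see that the value, or boundary value, of $J$ on $\R$ is $J_{X,\alpha_0}$. Substitution in \eqref{eq:int} gives \eqref{eq:laplace}.
\end{proof}

\section{The quasi-classical limit}\label{sec:limit}

Theorem~\ref{th:volume} follows by taking $\kappa=\kappa_\mu$ and $\kappa=\kappa_X$ in the next proposition. The use of concavity on a horizontal contour goes back to \cite{BGP}. The flat tetrahedra are handled by moving the contour along the conjugate gradient, in the manner of \cite{MS}.

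\begin{proposition}\label{prop:asym}
Let $\alpha_0$ be complete. Let $\kappa$ be a Gaussian distribution, independent of $\hbar$, whose Lagrangian $L$ contains $E$. Then $|\langle\kappa,f_{\alpha_0}\rangle|\,e^{\Vol(M\setminus K)/2\pi\hbar}$ has a finite positive limit as $\hbar\to0$.
\end{proposition}

\begin{proof}
Write $\kappa$ as a multiple of $\delta_Ue^{\ii\pi q}$, and substitute $t=Q\xi/2\pi$. By Lemma~\ref{lem:classical},
\[
f_T(Q\xi/2\pi)=e^{\varphi_T(\xi)/2\pi\hbar}A_T(\xi)
\]
on a fixed strip around $\R$. The amplitude $A_T$ is holomorphic and uniformly bounded, and it converges to a nowhere vanishing function as $\hbar\to0$. For $\varepsilon_T=1$,
\[
\varphi_T(\xi)=\alpha_3\xi+\ii\Li(z),\qquad \varphi_T'(\xi)=\alpha_3-\ii\log(1-z),\qquad z=e^{\xi+\ii\alpha_1}.
\]
For $\varepsilon_T=-1$ one takes the function conjugate to this on $\R$. In both cases $\varphi_T''$ is bounded on the strip. The exponent of the integral over $U$ is $S/2\pi\hbar$, where
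\[
S(\xi)=\sum_T\varphi_T(\xi_T)-\tfrac\ii2\,q(\xi).
\]
For real $\xi$, define $w(\xi)\in V$ by
\[
w_T(\xi)=(\xi_T,\im\varphi'_T(\xi_T))=(\log|z|,-\varepsilon_T\log|1-z|).
\]
The description of $L$ in Appendix~B shows that, for $\xi\in U$,
\begin{equation}\label{eq:dist}
\dist(w(\xi),L)\le|dS(\xi)|,\qquad\text{and}\qquad w(\xi)\in L\iff\im dS(\xi)=0 .
\end{equation}

\emph{The critical point.} Choose $\xi^0_T$ so that the triangle $0,1,z$ is similar to the horospherical section of the straightened tetrahedron $T$, with the angle $\alpha_1$ at $0$ and $\alpha_3$ at $1$. The sides opposite to $\alpha_1,\alpha_2,\alpha_3$ have lengths $|1-z|,1,|z|$. So $w_T(\xi^0)$ is the triple of negative logarithms of these lengths.

Let $\ell(e)$ be the signed length of the edge $e$, truncated at a fixed horospherical torus. The same three sides are proportional to $e^{y_j(\ell)/2}$, $j=1,2,3$, also when $T$ is flat. Hence $w(\xi^0)=-y(\ell)/2\in E\subset L$. In particular $\xi^0\in U$ and $\im dS(\xi^0)=0$.

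If $T$ is flat, then $\re\varphi_T$ vanishes on $\R$. If $T$ is thick, then
\[
\re\varphi_T'=\alpha_3+\arg(1-z),\qquad\re\varphi_T''=-\frac{\im z}{|1-z|^2}<0 .
\]
So $\re\varphi_T$ is strictly concave, with its maximum at $\xi_T^0$. The maximal value is
\[
-\arg(1-z)\log|z|-\im\Li(z)=-\Vol(T).
\]
Thus $dS(\xi^0)=0$. Put $\chi(r)=\min(r,r^2)$, and let $\theta(\xi)$ be the norm of the components of $\xi-\xi^0$ on the thick tetrahedra. For some $c>0$,
\begin{equation}\label{eq:concave}
\re S(\xi)\le-\Vol(M\setminus K)-c\,\chi(\theta(\xi)),\qquad\xi\in U,
\end{equation}
with equality at $\xi^0$.

\emph{The flat directions.} The functional $\Omega(v_{e_j},\cdot)$ vanishes on $L$. By \eqref{eq:dist}, its value on $w(\xi)-w(\xi^0)$ is $O(|dS(\xi)|)$. This value is the sum of $\pm(\xi_{T_j}-\xi^0_{T_j})$ and of terms coming from the thick tetrahedra and from $T_1,\dots,T_{j-1}$. Each $w_T$ is Lipschitz, so induction on $j$ gives
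\begin{equation}\label{eq:coercive}
|\xi-\xi^0|\le C\bigl(\theta(\xi)+|dS(\xi)|\bigr),\qquad\xi\in U .
\end{equation}

\emph{The contour.} For a small fixed $\beta>0$, put
\[
h(\xi)=-\beta\,\frac{\overline{\nabla S(\xi)}}{\sqrt{1+|\nabla S(\xi)|^2}}\in U\otimes\mathbb C .
\]
Both $h$ and its differential are $O(\beta)$. As $S''$ is bounded, Taylor's formula gives
\[
\re S(\xi+sh(\xi))\le\re S(\xi)-\frac{s\beta}{2}\,\frac{|\nabla S(\xi)|^2}{\sqrt{1+|\nabla S(\xi)|^2}},\qquad0\le s\le1 .
\]
Together with \eqref{eq:concave} and \eqref{eq:coercive}, this yields
\begin{equation}\label{eq:peak}
\re S(\xi+h(\xi))\le-\Vol(M\setminus K)-c'\chi(|\xi-\xi^0|)
\end{equation}
for some $c'>0$.

Multiply $f_{\alpha_0}$ by $e^{-\epsilon\sum t_T^2}$. Stokes' theorem then allows us to move the integral from $U$ to the contour $\{\xi+h(\xi)\}$. Let $\epsilon\to0$, using Lemmas~\ref{lem:cone} and~\ref{lem:pair} on $U$, and \eqref{eq:peak} on the new contour. We find that $\langle\kappa,f_{\alpha_0}\rangle$ equals an absolutely convergent integral over the new contour.

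Finally, substitute $\xi=\xi^0+\sqrt\hbar\,\zeta$. The resulting factor $\hbar^{\dim U/2}$ cancels the factor $Q^{\dim U}$ from the first substitution. The function $(S(\xi+h(\xi))-S(\xi^0))/\hbar$ converges to a quadratic form in $\zeta$. By \eqref{eq:peak}, this form has negative definite real part, and the convergence of the integrals is dominated. The limit is a nonzero Gaussian integral, multiplied by the limit of $\prod_TA_T(\xi_T^0)$ and by $\det(1+dh(\xi^0))\neq0$.
\end{proof}

\section{H-triangulations}\label{sec:H}

Let $X$ be an ideal triangulation of $M\setminus K$. The cusp torus $\mathbb T$ maps onto $P$, covering each region twice. A simple meridian in general position projects to an immersed curve $\bar\mu$, which cuts the regions along \emph{chords}. Attach a disc to $P$ along $\bar\mu$.

In $M$, the complement of the resulting special spine is an open solid torus cut along a meridian disc, hence a ball. The dual triangulation $Y$ therefore has one vertex, and the edge dual to the disc is $K$. We say that $Y$ \emph{lies over} $X$. This is a version of the inflation of Jaco and Rubinstein \cite{JR}.

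Besides the tetrahedra of $X$, the triangulation $Y$ has a set $\Theta$ of \emph{thin} tetrahedra. There is one for each crossing of $\bar\mu$ with a triple line, and it contains $K$ once. There is also one for each double point of $\bar\mu$, and it contains $K$ as a pair of opposite edges. We write $n_T=1$ or $n_T=2$ accordingly, and we order the vertices of $T\in\Theta$ so that $03$ is $K$.

\begin{proposition}\label{prop:residue}
Let $Y$ lie over $X$. Suppose that a layered shape $\alpha_0$ of $X$ extends to an assignment $\alpha^Y$ on $Y$ which has weight $\omega_0$ and gives each thin tetrahedron angles $(\beta,\pi-\beta,0)$ with $0<\beta<\pi$. Then
\[
\lim_{\alpha\to\alpha^Y}\Phi\left(\frac{\pi-\omega_Y(K)}{2\pi\ii\sqrt\hbar}\right)Z_\hbar(Y,\alpha)\doteq J_{X,\alpha_0}(\hbar,0).
\]
For absolute values, it suffices that $\omega_Y\to\omega_0$.
\end{proposition}

The triangulation $Y$ is admissible, and its spine has $H^1=0$. So its lattice of length systems is $\ZZ_Y=\Z^{\Delta_1(Y)}/\Z$, and $\kappa_Y$ has the measure $|H_1(M,\Z)|^{-1}dl$. Fix $T_*\in\Theta$ with $n_{T_*}=1$, and put $\Theta'=\Theta\setminus\{T_*\}$.

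\begin{lemma}\label{lem:jump}
The map $l\mapsto\bigl(t_{T_*},(\tau_T)_{T\in\Theta'}\bigr)$ sends $\ZZ_Y$ onto $\Z^\Theta$. Let $\mathcal K$ be its kernel. The projection to $V(X)$ maps $\mathcal K\otimes\R$ isomorphically onto $L_\mu$, and the image of $\mathcal K$ has the same covolume as $\Lambda\oplus\Z v_\mu$.
\end{lemma}

\begin{proof}
A face of $Y$ containing $K$ is dual to a segment of $\bar\mu$. Define the \emph{jump} of $l$ at this segment as the value of $l$ on the side of the face at the initial end of $K$, minus its value on the side at the final end. This is the difference of the values of $l$ on the two pieces of a region which the segment separates. Orient $\bar\mu$ positively around $K$. By \eqref{eq:corner}, the jump changes by $-\tau_T$ each time $\bar\mu$ passes through $T\in\Theta$.

Conversely, prescribe integers $\tau_T$ with $\sum n_T\tau_T=0$, and one initial jump. These determine all the jumps, and the jumps are compatible around each double point. As the regions of $P$ are discs, they are the jumps of an integral function $l$, unique up to one constant on each region. The value $l(K)$ is still free, and it enters $t_{T_*}$ with coefficient $-1$. This proves surjectivity. It also shows that $\mathcal K$ consists of the functions with a constant jump $j$, normalized by $t_{T_*}=0$, and that every $j\in\Z$ occurs.

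The functions with $j=0$ come from $\Z^{\Delta_1(X)}/\Z$, and they map isomorphically onto $\Lambda$. For general $j$, we apply \eqref{eq:hol} on $X$. A crossing of a face of $X$ becomes, in $Y$, a passage through a row of thin tetrahedra. Each of them adds $\pm j$ to the two sides at the corner through which $\mu$ passes, and leaves the third side unchanged. This changes $\eta$ by $\mp2j$ at that corner, and does not change it at the other two.

Hence the image $v\in V(X)$ of $l$ satisfies $\Omega(v_\gamma,v)=\pm2j\,\gamma\cdot\mu$ for every closed normal curve $\gamma$. Small loops around the ends of the edges give $v\in E^\perp$. The theorem of Neumann and Zagier then gives $v\equiv\pm jv_\mu\pmod E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:residue}]
The vector $v_K\in L_Y$ has the components $(t,\tau)=(-n_T,0)$ on the thin tetrahedra, and vanishes on the others. So $\kappa_Y$ is invariant under the corresponding translations. Let $\kappa'$ be its restriction to $t_{T_*}=0$. Then
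\[
\langle\kappa_Y,f_\alpha\rangle=\langle\kappa',f_{\alpha|X}\otimes G\rangle,\qquad
G(t)=\int_\R\prod_{T\in\Theta}f_T(t_T-n_Ts)\,ds,
\]
where $t\in\R^{\Theta'}$ and $t_{T_*}=0$.

Put $\epsilon=Q\omega_Y(K)=Q\sum_\Theta n_T\alpha_3(T)$. For $T\in\Theta$ and $\alpha$ near $\alpha^Y$, the angles $\alpha_1,\alpha_2$ are bounded below. By \eqref{eq:split}, each derivative of $f_T$ is $O(e^{Q\alpha_3t})$ for $t\le0$ and $O(e^{-ct})$ for $t\ge0$, with a uniform $c>0$.

Let $s_0=\max_\Theta t_T/n_T$. The integrand of $G$, and each of its $t$-derivatives, is $O(e^{-\epsilon(s-s_0)})$ for $s\ge s_0$ and $O(e^{-c(s_0-s)})$ for $s\le s_0$. So every derivative of $\epsilon G$ is bounded, uniformly in $t$ and $\alpha$. For fixed $t$ and $s\to+\infty$, by \eqref{eq:tail}, the integrand equals
\[
e^{-\epsilon s}\,e^{Q\sum_\Theta\alpha_3(T)t_T}\bigl(1+O(e^{-cs})\bigr).
\]
Hence $\epsilon G\to1$ pointwise as $\alpha\to\alpha^Y$.

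The functions $f_{\alpha|X}\otimes\epsilon G$ are thus bounded along $\Gamma\times\{\tau=0\}$. A vector of the Lagrangian of $\kappa'$ which lies in this cone comes from $\mathcal K\otimes\R$. Its projection to $V(X)$ lies in $L_\mu\cap\Gamma=\{0\}$, so the vector is zero by Lemma~\ref{lem:jump}. By Lemma~\ref{lem:pair},
\[
\epsilon\langle\kappa_Y,f_\alpha\rangle\to\langle\kappa',f_{\alpha_0}\otimes1\rangle=\langle\kappa'',f_{\alpha_0}\rangle,
\]
where $\kappa''$ is the integral of $\kappa'$ over $\R^{\Theta'}$.

To identify $\kappa''$, apply Lemma~\ref{lem:phase} to the phase function of $Y$, with $t_{T_*}=0$ and with the $t_T$, $T\in\Theta'$, among the integration variables. The resulting measure is
\[
|H_1(M,\Z)|^{-1}\,\delta(t_{T_*})\prod_{T\in\Theta'}\delta(\tau_T)\,dl .
\]
By Lemma~\ref{lem:jump}, this is the measure of Definition~\ref{def:kappa}. So $\kappa''\doteq\kappa_\mu$. The argument of $\Phi$ in the statement is $-\ii Q/2+\ii\epsilon/2\pi$, and \eqref{eq:zero} completes the proof of the first claim.

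For the second claim, note that $L_Y$ is spanned by the edge vectors of $Y$ and is Lagrangian. Two shapes with the same weights therefore differ by some $\delta$ with $\delta^\sharp\in L_Y$. By \eqref{eq:shift}, their partition functions agree up to a phase.

Let $\alpha$ be a shape with weight $\omega_Y$. By Hoffman's bound for linear inequalities \cite{Ho}, there are non-negative angles with the same weight within $O(|\omega_Y-\omega_0|)$ of $\alpha^Y$. Moving them slightly towards $\alpha$ makes them positive. So we may assume that $\alpha\to\alpha^Y$.
\end{proof}

\section{Invariance under Pachner moves}\label{sec:pachner}

\begin{proposition}\label{prop:pachner}
Let $(X',\alpha')$ be obtained from $(X,\alpha)$ by a $3$--$2$ move along a balanced edge $e$, preserving the weights of the other edges. If $\alpha$ and $\alpha'$ are layered, then $J_{X,\alpha}\doteq J_{X',\alpha'}$.
\end{proposition}

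\begin{proof}
We can approximate $\alpha$ by shapes for which $e$ is balanced, and the move takes shapes to shapes. So we may assume that all angles are positive.

Let $B$ and $B'$ be the two triangulations of the bipyramid, with tetrahedra $1,2,3$ and $4,5$. For a suitable order of the five vertices, the charged pentagon identity \cite[Proposition~2]{AK} says that $Z_\hbar(B)\doteq Z_\hbar(B')$, as distributions in the six boundary face variables. Pair both sides with a test function $g$ and repeat the proof of Proposition~\ref{prop:kernel}, counting the boundary variables among the $t$'s.

The length systems on $B$ and $B'$ are just the functions on their edges, modulo constants. The Wigner function of $g$ is evaluated on the boundary coordinates $(x,\mp p)$, which determine the nine boundary lengths up to a constant. Since Wigner functions span a dense subspace of the Schwartz space, we obtain
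\begin{equation}\label{eq:pent}
\int_\R W_1W_2W_3\,dl_e=W_4W_5
\end{equation}
as functions of these nine lengths.

Every vector of $v_e^\perp$ is represented on $B$ by a function on its ten edges. Forgetting $l_e$ gives the symplectic isomorphism $v_e^\perp/\R v_e\cong V(X')$ of \cite[Theorem~2]{AK}. By \eqref{eq:hol}, it preserves the functionals $\Omega(v_\gamma,\cdot)$, because the interior faces of $B$ and $B'$ contribute nothing to them. It therefore matches $u$ and $v_\mu$ modulo $E$. It also maps $\Lambda/\Z v_e$ onto the lattice $\Lambda$ of $X'$.

In symplectic coordinates where $v_e$ is the first position direction, let $R$ be integration over the first variable. This operator intertwines the $\rho(v)$ with $v\in v_e^\perp$, and it integrates Wigner functions along $v_e$. Equation \eqref{eq:pent} gives $Rf_\alpha\doteq f_{\alpha'}$. Comparison of measures shows that $\kappa_\mu$ for $X$ is, up to a phase, the pull-back under $R$ of $\kappa_\mu$ for $X'$. The proposition follows.
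\end{proof}

\section{Epstein--Penner triangulations}\label{sec:EP}

The first lemma adapts the argument used for the 3D index in \cite{GHRS}.

\begin{lemma}\label{lem:connect}
Any two Epstein--Penner triangulations of $M\setminus K$ are related by $2$--$3$ and $3$--$2$ moves through triangulations with complete layered shapes.
\end{lemma}

\begin{proof}
In the Klein model, a cell is a convex polytope with its vertices on a sphere. A flip of a triangulation of the cell is thus supported on five points in general position, or on four coplanar points. In the first case it is a Pachner move.

Suppose that the four points lie in a face. The flip then exchanges the two triangulations of a pyramid over a quadrilateral. A $2$--$3$ move on the first of them produces the second, together with a flat tetrahedron on the base. We add this tetrahedron to the adjacent stack.

If the four points do not lie in a face, the flip takes place in two pyramids with a common base. We perform the same $2$--$3$ move in one pyramid, and its inverse in the other. The diagonals of the intermediate flat tetrahedron are interior edges of the cell, so they belong to no other flat tetrahedron. In all cases the shapes remain complete and layered.

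The regular triangulations of a polytope are connected by flips \cite[Chapter~7]{GKZ}, and for each vertex they include a cone from that vertex. Two cones with the same apex differ by flips in the faces. So we can arrange that our two triangulations agree on all cells, and differ only in their stacks.

Consider the stack on a polygon $F$. By the same moves in both triangulations, make the cell below $F$ a cone from a vertex not in its face $F$. The flat tetrahedra of the stack can now be absorbed into this cone by $3$--$2$ moves, starting from the bottom. The result depends only on the top triangulation of $F$. Repeating this for each polygon makes the two triangulations equal.
\end{proof}

\begin{lemma}\label{lem:angles}
Over every Epstein--Penner triangulation $X$ there lies an H-triangulation $Y$ which, with the complete shape $\alpha_0$, satisfies the hypothesis of Proposition~\ref{prop:residue}.
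\end{lemma}

\begin{proof}
We regard dihedral angles as attached to the corners of the dual regions. The canonical decomposition is dual to the Ford complex \cite{EP}. Vertical projection of the Ford faces tiles the Euclidean torus $\mathbb T$ by convex polygons. Each region of the Ford complex corresponds to two of these polygons, identified by an orientation reversing Euclidean isometry. The exterior angles of the polygon are the dihedral angles of the cells along the dual edge.

\emph{A straight meridian.} Take for $\mu$ a closed geodesic of $\mathbb T$, and suppose first that it projects to a curve in general position. Its chords cut each region into convex polygons. Give each new corner its exterior angle. Give the angle $0$ to the corners of the meridian disc and, at each crossing with a Ford edge, to the sheets which $\bar\mu$ does not enter.

Every piece of a region then has angle sum $2\pi$. At each new vertex, the four pieces adjacent to $\bar\mu$ receive the angles $\beta,\pi-\beta,\beta,\pi-\beta$, with $0<\beta<\pi$, and opposite pieces receive equal angles.

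\emph{General position.} We may choose the geodesic so that it avoids the vertices, and so that no two chords coincide with the same direction. Indeed, a face pairing which preserves the direction of $\mu$ reverses the transverse coordinate, so such a coincidence occurs for only countably many geodesics.

Two chords may still coincide with opposite directions. They are then not consecutive along $\mu$, and their left hand sides agree. Number the crossings of $\mu$ with the sides of the polygons as $1,\dots,N$. Slide the $i$-th crossing along its side, so that it moves a distance close to $i\epsilon$ to the left of $\mu$, and join the new points by straight chords. For small $\epsilon$ and generic choices, the curve is in general position. Chords which coincided become disjoint, unless one of them is the chord from $N$ to $1$. So there is at most one crossing of formerly coincident chords, which we call exceptional.

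We now compute all angles as though every chord had one fixed direction in $\mathbb T$, obtained by turning the direction of $\mu$ through a small angle $\epsilon'\ne0$. This turns the chords on the two sides of a region in opposite senses. We choose the sign of $\epsilon'$ so that, at the exceptional crossing, the assigned directions cross in the same sense as the actual chords.

All new angles then lie in $(0,\pi)$, are close to the actual exterior angles, and have the pattern described above. The angle sum of a piece is a multiple of $2\pi$ which is close to $2\pi$. Hence it equals $2\pi$.

\emph{Passing to $P$.} The spine $P$ is obtained from the Ford complex by resolving its vertices and edges. In a region dual to an edge of the canonical decomposition, this subdivides the old exterior angles and adds corners of angle $0$, which come from the flat tetrahedra. The angle sums do not change.

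Let a Ford edge be dual to the polygon $F$. We let $\bar\mu$ cross it at the level of the bottom triangulation of $F$. A crossing at a corner of $F$ becomes a string of crossings, one for each triangle at that corner. They are joined by chords in the regions dual to the diagonals. We give all crossings of a string the same angles, and we keep the order of the strings along the Ford edge, so that the new chords are disjoint.

The region dual to a bottom diagonal has total angle $\pi$ below this level, and total angle $\pi$ above it. Each chord contributes $\beta+(\pi-\beta)=\pi$ to the piece on either side of it. So each piece of this region also has angle sum $2\pi$. The remaining regions are not cut.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Define $J_{M,K}=J_{X,\alpha_0}$, where $X$ is an Epstein--Penner triangulation and $\alpha_0$ is its complete shape. By Lemma~\ref{lem:connect} and Proposition~\ref{prop:pachner}, this function is independent of $X$, up to a phase depending only on $\hbar$. The Epstein--Penner decomposition of a one-cusped manifold is canonical, so the function depends only on $(M,K)$.

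Part (1) is Theorem~\ref{th:jones}. Part (2) follows from Lemma~\ref{lem:angles} and Proposition~\ref{prop:residue}, since $\alpha^Y$ is a limit of shapes. Part (3) is Theorem~\ref{th:volume}. \qed

\section*{Appendix A. Faddeev's quantum dilogarithm}

Let $\sigma=\la/Q$, so that $\sigma(1-\sigma)=\hbar$. After rescaling the integration variable, the definition of $\Phi$ reads
\begin{equation}\label{eq:def}
\log\Phi\left(\frac{Q\xi}{2\pi}\right)=\int_{\R+\ii0}\frac{e^{-\ii\xi s}\,ds}{4s\sinh(\pi\sigma s)\sinh(\pi(1-\sigma)s)},\qquad|\im\xi|<\pi .
\end{equation}
The integrand is symmetric under $\sigma\leftrightarrow1-\sigma$, so it is holomorphic in $\hbar$ near $\R_{>0}$. We use the following identities from \cite[Appendix~A]{AK}, in which $\zeta$ is a constant of modulus one:
\begin{equation}\label{eq:inversion}
\begin{gathered}
\Phi(z)\Phi(-z)=\zeta e^{\ii\pi z^2},\qquad\overline{\Phi(z)}=1/\Phi(\bar z),\\
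\Phi(z-\ii\la^{\pm1}/2)=(1+e^{2\pi\la^{\pm1}z})\,\Phi(z+\ii\la^{\pm1}/2).
\end{gathered}
\end{equation}

Raising the contour in \eqref{eq:def} slightly, we get, for some $c>0$,
\begin{equation}\label{eq:tail}
\log\Phi(Q\xi/2\pi)=O(e^{c\re\xi})\qquad(\re\xi\to-\infty).
\end{equation}
This is uniform on closed substrips and locally uniform in complex $\hbar$. By Cauchy's estimates, it also holds for all derivatives in $\xi$ and $\hbar$.

Put $z_0=\ii(\la-\la^{-1})/2$. The functional equations give
\[
\Phi(z-\ii Q/2)=(1-e^{2\pi\la^{\pm1}z})\,\Phi(z\pm z_0).
\]
Multiply these two equations, and apply the inversion relation at $z_0$, noting that $z_0^2$ is real. This gives
\begin{equation}\label{eq:zero}
\Phi(-\ii Q/2)=0,\qquad|\Phi'(-\ii Q/2)|=2\pi .
\end{equation}

Estimates like the following one appear in \cite{BGP,BW}. We include a short proof.

\begin{lemma}\label{lem:classical}
On each strip $|\im\xi|\le\pi-\beta$ with $\beta>0$,
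\[
\log\Phi(Q\xi/2\pi)=\frac{\Li(-e^\xi)}{2\pi\ii\hbar}+r_\hbar(\xi),
\]
where $r_\hbar$ is holomorphic, is bounded uniformly for $0<\hbar<1/4$, and converges locally uniformly as $\hbar\to0$.
\end{lemma}

\begin{proof}
Take $0<\sigma<1/2$, so that $\sigma\to0$ with $\hbar$. By summing residues,
\[
\frac{\Li(-e^\xi)}{2\pi\ii}=\int_{\R+\ii0}\frac{e^{-\ii\xi s}\,ds}{4\pi s^2\sinh\pi s}.
\]
Put $k(x)=\coth x-1/x$. The identity
\[
\frac1{\sinh a\sinh b}=\frac{\coth a+\coth b}{\sinh(a+b)}
\]
turns \eqref{eq:def} into
\[
r_\hbar(\xi)=\int_{\R+\ii0}e^{-\ii\xi s}\,\frac{k(\pi\sigma s)+k(\pi(1-\sigma)s)}{4s\sinh\pi s}\,ds .
\]
The function $k$ is bounded on $|\im x|\le\pi/2$. For $\re\xi\le0$, move the contour to $\im s=1/2$. For $\re\xi\ge0$, move it to $\im s=-1/2$, which picks up the constant $-\ii\pi/6$. In both cases the integrand is $O(e^{-\beta|s|})$ uniformly, and it converges as $\sigma\to0$.
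\end{proof}

\section*{Appendix B. Gaussian distributions}

For $v=(t_0,\tau_0)\in V=\R^N\oplus\R^N$, the Weyl operator and the Wigner function are
\begin{gather*}
\rho(v)f(t)=e^{2\pi\ii\tau_0\cdot(t-t_0/2)}f(t-t_0),\\
W_f(t,\tau)=\int f(t+s/2)\overline{f(t-s/2)}e^{-2\pi\ii\tau\cdot s}ds .
\end{gather*}
One has $\rho(v)\rho(v')=e^{\ii\pi\Omega(v,v')}\rho(v+v')$. The function $W_f$ determines $f$ up to a phase. Linear symplectic changes of coordinates are implemented by metaplectic operators, which preserve the Schwartz space and are compatible with $\rho$ and $W$. See \cite{Fo} for these facts.

A \emph{Gaussian distribution} is a nonzero multiple $\kappa$ of $\delta_U(t)e^{\ii\pi q(t)}$, where $U\subset\R^N$ is a subspace and $q$ is a real quadratic form on $U$. Its \emph{Lagrangian} is
\[
L=\{(t,\tau)\mid t\in U,\ \tau|_U=q(t,\cdot)\},
\]
and $\rho(v)\kappa=\kappa$ for $v\in L$. Its \emph{measure} is the Haar measure $\nu$ on $L$ for which
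\[
|\langle\kappa,f\rangle|^2=\int_LW_f\,d\nu .
\]
Here the pairing is antilinear in $\kappa$. Every pair $(L,\nu)$ arises in this way, and determines $\kappa$ up to a phase.

\begin{lemma}\label{lem:phase}
Let $\Psi(w,t)$ be a real quadratic form for which the linear forms $\partial\Psi/\partial w_i$ are independent. Then $\int e^{2\pi\ii\Psi}f(t)\,dw\,dt=\langle\kappa,f\rangle$ for a Gaussian distribution $\kappa$. The map $(w,t)\mapsto(t,-\partial_t\Psi)$ is an isomorphism from $\{\partial_w\Psi=0\}$ onto its Lagrangian, and carries $\delta(\partial_w\Psi)\,dw\,dt$ to its measure.
\end{lemma}

\begin{proof}
After a linear change of $w$ and a shift by a linear function of $t$, we have
\[
\Psi=q_1(w')+w''\cdot Bt+q_2(t),
\]
with $q_1$ nondegenerate and $B$ surjective. The integral over $w$ is then a Fresnel constant times $\delta(Bt)e^{2\pi\ii q_2(t)}$. This proves everything except the formula for the measure.

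Write the squared modulus as a double integral over $(w\pm w_1/2,\,t\pm t_1/2)$. Its phase is $w_1\cdot\partial_w\Psi+t_1\cdot\partial_t\Psi$. Integrating over $w_1$ and $t_1$ gives
\[
\int\delta(\partial_w\Psi)\,W_f(t,-\partial_t\Psi)\,dw\,dt .
\]
The computation is justified by inserting $e^{-\epsilon|w|^2}$ and letting $\epsilon\to0$.
\end{proof}

We also need a quantitative form of H\"ormander's global wave front set \cite{Hor}. Let $g(t)=2^{N/4}e^{-\pi|t|^2}$, and put $\hat f(v)=\langle\rho(v)g,f\rangle$. A family of temperate distributions is \emph{bounded along} a closed cone $\Gamma\subset V$ if, for some $r$ and all $k$,
\[
|\hat f(v)|\le C_k(1+|v|)^r(1+\dist(v,\Gamma))^{-k}
\]
uniformly in the family. Integration by parts and the decay of $g$ give the following facts.
\begin{itemize}
\item Functions whose derivatives of each order are uniformly bounded form a family bounded along $\{\tau=0\}$.
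\item If such functions of one variable are supported in a half-line, the cone can be replaced by the corresponding ray. It can be replaced by $\{0\}$ if the family is bounded in the Schwartz space.
\item Multiplication by $e^{\pm\ii\pi t^2}$ shears the cone by $(t,\tau)\mapsto(t,\tau\pm t)$. Differentiation and multiplication by polynomials preserve the cone.
\item Tensor products are bounded along the product of the cones.
\end{itemize}

\begin{lemma}\label{lem:pair}
Let $\kappa$ be a Gaussian distribution with Lagrangian $L$, and let $\Gamma\cap L=\{0\}$. Then $\langle\kappa,\cdot\rangle$ extends to all distributions bounded along $\Gamma$, and it is continuous under weak convergence within a bounded family.

If moreover $u\notin L$ and $\Gamma\cap(L+\R u)=\{0\}$, then $x\mapsto\langle\kappa,\rho(xu)f\rangle$ is a Schwartz function. Its integral is the pairing of $\int\rho(-xu)\kappa\,dx$ with $f$.
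\end{lemma}

\begin{proof}
For Schwartz functions $f$ we have $\langle\kappa,f\rangle=\int_V\overline{\hat\kappa}\,\hat f\,dv$, and we take this as the definition in general. A Gaussian integration gives $|\hat\kappa(v)|\le Ce^{-c\dist(v,L)^2}$. By homogeneity, $\dist(v,L)+\dist(v,\Gamma)\ge c|v|$. So the integrand decays rapidly, uniformly in the family, and dominated convergence applies.

For the second part, replace $\kappa$ by $\rho(-xu)\kappa$ and use
\[
\dist(v,L-xu)+\dist(v,\Gamma)\ge c(|v|+|x|).
\]
This gives rapid decay in $x$ and justifies Fubini's theorem. Derivatives in $x$ amount to applying linear combinations of the $t_i$ and $\partial/\partial t_i$ to $f$, which preserves boundedness along $\Gamma$.
\end{proof}

\end{document}
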